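# The Fleming–Viot selection principle for Markov chains: a sharp criterion and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** The selection conjecture says that the stationary empirical measure of the Fleming–Viot particle system converges, as the number of particles grows, to the Yaglom limit of the driving process. We study it for a class of countable chains that contains the whole Ferrari–Kesten–Martínez–Picco class. We prove ergodicity, tightness and convergence of the killing rate throughout this class. We prove selection of minimal quasi-stationary distributions when $\sum_i q(x_i)^{-2}=\infty$ along every backward path, where $q$ is the total jump rate. This covers bounded rates, and in particular the biased random walk. We also prove selection for $\lambda_*$-recurrent chains, birth–death chains and subcritical Galton–Watson processes. Finally, we show that the summability condition is sharp and that the general conjecture is false.

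## 1. Introduction

Let $X$ be an irreducible, non-explosive continuous-time Markov chain on a countably infinite set $E$, with jump rates $q(x,y)$ and killing rate $\kappa(x)$. Write $q(x)=\kappa(x)+\sum_{y\ne x}q(x,y)$. Let $\tau$ be the killing time, $Q$ the generator and $P_t$ the sub-Markov semigroup. We give the set $\mathcal P(E)$ of probability measures the distance $\|\mu-\nu\|=\sup_{0\le f\le1}|\mu(f)-\nu(f)|$. The *conditioned evolution* is
$$\Phi_t\mu=\mu P_t/\mu P_t1 .$$

A *quasi-stationary distribution* (QSD) of rate $\lambda$ is a $\nu\in\mathcal P(E)$ with $\nu P_t=e^{-\lambda t}\nu$. It is the *Yaglom limit* if $\Phi_t\delta_x\to\nu$ for every $x$. The number
$$\lambda_*=\liminf_{t\to\infty}-t^{-1}\log \mathbb P_x(\tau>t)$$
is finite and independent of $x$, and every QSD has rate at most $\lambda_*$. Let $\mathcal M$ be the set of QSDs of rate $\lambda_*$. When it is nonempty, it is the set of *minimal* QSDs, those minimising $\mathbb E_\nu\tau$.

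In the Fleming–Viot system $\xi_t\in E^N$, the $N$ particles move as independent copies of $X$. A particle that dies restarts at once from the position of one of the others, chosen uniformly. Let $m_t$ be the empirical measure. If the system is positive recurrent, let $m^N$ be the empirical measure under its stationary law, and let $\lambda_N$ be the stationary death rate per particle.

Groisman and Jonckheere state the following selection principle in [13, §3.3], and its version for minimal QSDs on countable spaces in [12, §2.2].

**Conjecture.** If $X$ has a Yaglom limit $\nu$, then the Fleming–Viot system is ergodic and $m^N\to\nu$.

### Previous results

When the QSD is unique, convergence is known for Brownian motion in bounded domains [7], for finite chains [2], and under a Doeblin condition [11]. It is also known for birth–death chains with $\sup_x\mathbb E_x\tau<\infty$ [20].

When there are infinitely many QSDs, Asselah, Ferrari, Groisman and Jonckheere [3] proved selection for subcritical Galton–Watson processes with an exponential moment. Villemonais [20] and Champagnat and Villemonais [8] proved it under a Lyapunov condition whose drift rate exceeds $\sup\kappa$. For Galton–Watson processes this needs a sufficiently high polynomial moment. The recent paper [1] applies the same criterion to Bellman–Harris processes.

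This condition fails for the biased random walk. For that walk ergodicity is proved in [4], and selection is recorded as open in [20] and [17]. Tough [17] proved selection for Brownian motion with constant drift, using a description of the domain of attraction of its Yaglom limit. He notes that such a description is the missing ingredient for the walk. He has also announced an extension to diffusions on the half-line [18].

### New results

We write $x\to\infty$ when $x$ leaves every finite set. The existence theorem for QSDs of Ferrari, Kesten, Martínez and Picco [10] assumes:

**(F)** $\lambda_*>0$, and $\mathbb P_x(\tau\le t)\to0$ as $x\to\infty$, for every $t$.

We use a weaker condition, which allows killing near infinity:

**(A)** $P_t(x,y)\to0$ as $x\to\infty$ for all $t,y$, and $\liminf_{x\to\infty}\mathbb P_x(\tau>t_0)>e^{-\lambda_*t_0}$ for some $t_0>0$.

Condition (F) implies (A), because $\mathbb P_x(\tau\le t+1)\ge P_t(x,y)\mathbb P_y(\tau\le1)$. Condition (A) implies $\lambda_*>0$.

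**Theorem 1.** Assume (A).

1. The Fleming–Viot system is positive recurrent for all large $N$. Under (F) this holds for all $N\ge2$.
2. $\lambda_N\to\lambda_*$.
3. The laws of $m^N$ are tight. Every limit point $\Pi$ is invariant under all $\Phi_t$, and
$$\int-\log(\mu P_t1)\,\Pi(d\mu)=\lambda_*t\qquad(t\ge0).\tag{1}$$

A *backward path* is a sequence $x_0,x_1,\dots$ with $x_{i+1}\neq x_i$ and $q(x_{i+1},x_i)>0$ for all $i$.

**Theorem 2.** Assume (A) and one of the following.

- (a) $\sum_iq(x_i)^{-2}=\infty$ along every infinite backward path.
- (b) $X$ is $\lambda_*$-recurrent, that is, $\int_0^\infty e^{\lambda_*t}P_t(x,x)\,dt=\infty$.
- (c) $X$ is a birth–death chain on $\{1,2,\dots\}$, killed only from $1$.
- (d) $X$ is a subcritical continuous-time Galton–Watson process.

Then $\mathcal M\ne\emptyset$ and $\operatorname{dist}(m^N,\mathcal M)\to0$ in probability. In cases (b)–(d), $\mathcal M$ is a single point.

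**Theorem 3.** Let $d_n\ge10$ satisfy $\sum1/d_n=\infty$ and $\sum1/d_n^2<\infty$. There is a chain satisfying (F), killed from a single state, with the following properties.

1. It has a Yaglom limit $\nu$, and $\mathcal M=\{\nu\}$.
2. Every backward path tending to infinity eventually follows one fixed ray, along which the total rates are $d_1,d_2,\dots$
3. For some $\delta>0$, $\ \limsup_N\mathbb P(\|m^N-\nu\|>\delta)\ge1/3$.

So the Conjecture is false in general. Moreover, condition (a) is sharp: its failure along a single ray, by any margin, can destroy selection.

**Examples.**

* *Biased random walk.* With up-rate $b$ and down-rate $d>b$, we get $m^N\to\nu$, where $\nu(x)=(1-r)^2xr^{x-1}$ and $r=\sqrt{b/d}$.
* *Birth–death chains.* Consider an almost surely absorbed birth–death chain that has a QSD. By monotonicity, either (F) holds or $\sup_x\mathbb E_x\tau<\infty$. So Theorem 2(c) and [20] give selection for every such chain.
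* *Galton–Watson processes.* Condition (F) holds for every irreducible subcritical process. No further moment assumption is needed.
* *Higher dimensions.* Condition (a) holds whenever $E\subset\mathbb Z^d$, jumps are bounded and $q(x)=O(1+|x|^{1/2})$. For instance, independent biased walks killed on leaving the orthant satisfy (A) and (a). After an exponential tilt, elements of $\mathcal M$ are positive harmonic functions of a killed centred walk. Such a function is unique up to a constant [6], so $m^N$ converges to the product of the one-dimensional limits.

When $\mathcal M$ has several elements, Theorem 2 does not say which of them is selected.

### Method

We follow the strategy of Choi, Sethuraman and Venkataramani [9] for sublinear preferential attachment. One takes subsequential fluid limits, transforms the nonlinear limit equation into a linear Kolmogorov equation on the whole time axis, and classifies its nonnegative solutions. This avoids any study of domains of attraction.

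The classification in [9] uses quasi-compactness, which fails here. We replace it by log-convexity in time. Related Widder-type results are known for graphs of bounded geometry [15], and the series $\sum q_i^{-2}$ is classical in the theory of convolution transforms [14]. The lower bound on $\lambda_N$ is Tough's argument [17]. The variance bound below is a form of an estimate of Villemonais [19].

## 2. Finite-time estimates

In Sections 2 and 3 we assume (A) and choose the time unit so that $t_0=1$. Put
$$c=\inf_x\mathbb P_x(\tau>1)>0,\qquad e^{-\lambda_\infty}=\liminf_{x\to\infty}\mathbb P_x(\tau>1).$$
Then $\lambda_\infty<\lambda_*$. The first part of (A) and the Markov property give, by induction,
$$\liminf_{x\to\infty}\mathbb P_x(\tau>n)\ge e^{-\lambda_\infty n}.\tag{2}$$
Let $J_t$ be the number of deaths up to time $t$. Set $w_t=(1-1/N)^{J_t}$ and $A_t=-\log w_t$.

**Lemma 4.** For each $t$, $\sup_{N,\xi}\mathbb E_\xi A_t^2<\infty$. For $0\le f\le1$,
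$$\mathbb E_\xi[w_tm_t(f)]=m_0P_tf,\qquad \operatorname{Var}_\xi(w_tm_t(f))\le3/N .$$

*Proof.* Given the past, each new life of a particle lasts longer than $1$ with probability at least $c$. So the number of deaths of one particle in a unit interval is dominated by a geometric variable. This proves non-explosion. Since $A_t\le2J_t/N$, it also proves the first claim.

Let $g_s=P_{t-s}f$, with value $0$ on a dead particle. Put
$$G_1(s)=\sum_ig_s(\xi_s^i),\qquad G_2(s)=\sum_{i\ne j}g_s(\xi^i_s)g_s(\xi^j_s).$$
Both are bounded martingales from one restart up to and including the next death. Averaged over the choice of survivor, the restart replaces $G_1$ by $\frac N{N-1}G_1$. It replaces $G_2$ by
$$G_2+\frac{2G_1^2}{N-1}\le\frac{N+1}{N-1}G_2+2 .$$
Hence $wG_1$ is a martingale. Since $(1-1/N)^2\frac{N+1}{N-1}\le1$, we also have
$$\mathbb E[w_t^2G_2(t)]\le G_2(0)+2\sum_{j\ge0}(1-1/N)^{2j}\le N^2(m_0P_tf)^2+2N .$$
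Finally, $N^2m_t(f)^2\le G_2(t)+N$. ∎

Applying the lemma to $f$ and to $1$ gives
$$\mathbb E_\xi|m_t(f)-\Phi_tm_0(f)|\le\frac{4}{\sqrt N\;m_0P_t1}.\tag{3}$$
We have $m_0P_t1\ge c^{\lceil t\rceil}$, and the variables $A_t$ are uniformly integrable over $N$ and $\xi$. So for each $t$,
$$\varepsilon_N(t):=\sup_\xi|\mathbb E_\xi A_t+\log m_0P_t1|\longrightarrow0\qquad(N\to\infty).\tag{4}$$
Jensen's inequality gives $\mathbb E_\xi A_n\ge-\log m_0P_n1$. Hence, for fixed $N$ and $\xi$,
$$\liminf_{n\to\infty}\mathbb E_\xi A_n/n\ge\lambda_* .\tag{5}$$

## 3. Proof of Theorem 1

**Positive recurrence.** Fix $N$ and an initial state. The system is irreducible. Suppose it is not positive recurrent.

Let $\bar E=E\cup\{\infty\}$ be the one-point compactification, and let $\boldsymbol\infty=(\infty,\dots,\infty)$. Along a subsequence, the averages over $0\le j<n$ of the laws of $(\xi_j,\xi_{j+1})$ converge to the law of a pair $(\eta,\eta')$ in $(\bar E^N)^2$. Here $\eta$ and $\eta'$ have the same law, and $\eta\notin E^N$ almost surely. We show that $\eta=\boldsymbol\infty$ almost surely.

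Let $K\subset E$ be finite. As $\xi\to\boldsymbol\infty$, we have $\mathbb E_\xi[w_1m_1(K)]=m_0P_1(K)\to0$, while $A_1$ stays tight. So $\mathbb P_\xi(m_1(K)>0)\to0$. It follows that $\mathbb P(\eta=\boldsymbol\infty,\eta'\ne\boldsymbol\infty)=0$. Since the marginals are equal,
$$\mathbb P(\eta\neq\boldsymbol\infty,\ \eta'=\boldsymbol\infty)=0.\tag{6}$$

Now let $\zeta\in\bar E^N$ have a coordinate $\zeta^j=\infty$, and let $I$ be the set of its finite coordinates. Start the system from a state $\xi$ that agrees with $\zeta$ on $I$. Let $G$ be the event that, during $[0,1]$, no particle outside $I$ dies, and each particle in $I$ dies exactly once and restarts from particle $j$. Then
$$\mathbb P_\xi(G)\ge\delta(\zeta):=(c/N)^N\prod_{i\in I}\mathbb P_{\zeta^i}(\tau<1)>0 .$$
On $G$, each position at time $1$ is the endpoint of a copy of $X$ started from some $\xi^l$ with $l\notin I$. For $i\in I$, this copy follows the first life of $j$ until the independent first death time of $i$, and then follows $i$. Therefore
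$$\mathbb P_\xi(G,\ m_1(K)>0)\le N\max_{l\notin I}P_1(\xi^l,K)\to0\qquad(\xi\to\zeta).$$
Passing to the limit on clopen neighbourhoods gives $\mathbb P(\eta=\zeta,\eta'=\boldsymbol\infty)\ge\delta(\zeta)\mathbb P(\eta=\zeta)$. Since $\bar E^N$ is countable, (6) yields $\eta=\boldsymbol\infty$ almost surely.

The function $a(\xi)=\mathbb E_\xi A_1$ is bounded, and $\mathbb EA_n=\sum_{j<n}\mathbb E\,a(\xi_j)$. So (5) gives
$$\lambda_*\le\limsup_{\xi\to\boldsymbol\infty}a(\xi).$$
By (4), the right side is at most $\lambda_\infty+\varepsilon_N(1)$. This is a contradiction for large $N$. Under (F), we have $\mathbb P_\xi(J_1>0)\to0$, so the right side is $0$ by Cauchy–Schwarz. This is a contradiction for every $N\ge2$.

**Tightness and the death rate.** Put $\tilde\lambda_N=-N\log(1-1/N)\lambda_N$, so that $\mathbb EA_t=\tilde\lambda_Nt$ in stationarity. These numbers are bounded by Lemma 4. They are at least $\lambda_*$ by (5) and the ergodic theorem.

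Every subsequence has a further subsequence along which $\tilde\lambda_N\to\lambda\ge\lambda_*$ and
$$\big((m^N(x))_{x\in E},\,(m^NP_n1)_{n\ge1}\big)\Rightarrow\big(\mu,(S_n)_{n\ge1}\big)$$
in the product topology. Here $\mu$ is a random sub-probability measure and $c^n\le S_n\le1$. By (4),
$$\lambda=\mathbb E[-n^{-1}\log S_n]\quad\text{for every }n.$$
Splitting $m^NP_n1$ over a large finite set and its complement, and using (2), gives
$$S_n\ge\mu P_n1+(1-\mu(E))e^{-\lambda_\infty n}.$$

Fix $o\in E$ and a sequence of integers $n$ along which $-n^{-1}\log\mathbb P_o(\tau>n)\to\lambda_*$. For every $x$ we have $\mu P_n1\ge\mu(x)P_1(x,o)\mathbb P_o(\tau>n)$. The reverse Fatou lemma along this sequence gives
$$\lambda_*\le\lambda\le\lambda_*\,\mathbb P(\mu(E)=1)+\lambda_\infty\,\mathbb P(\mu(E)<1).$$
Hence $\lambda=\lambda_*$ and $\mu(E)=1$ almost surely. On $\mathcal P(E)$ the product topology is the total variation topology. This proves part 2 and tightness.

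Each $\Phi_t$ is continuous on $\mathcal P(E)$. So (3) and stationarity show that every limit point is invariant, and (4) gives (1). ∎

## 4. Proof of Theorem 2

Let $\Pi$ be a limit point. It suffices to show that $\Pi(\mathcal M)=1$ and to prove the uniqueness claims.

By Kolmogorov's extension theorem there is a stationary process $(\mu_t)_{t\in\mathbb R}$ with marginal $\Pi$ and $\mu_{s+t}=\Phi_t\mu_s$. For $t\ge0$ put
$$u_t=\mu_0P_t,\qquad u_{-t}=\mu_{-t}/\mu_{-t}P_t1 .$$
Then $u$ solves the linear equation on the whole time axis:
$$u_{s+t}=u_sP_t\qquad(s\in\mathbb R,\ t\ge0).$$
Each function $u(x):t\mapsto u_t(x)$ is positive and continuous.

We use two observations.

**(O1)** If $\mu_0$ is almost surely a QSD, then $\Pi(\mathcal M)=1$. Indeed, its rate is at most $\lambda_*$, and by (1) the rate has mean $\lambda_*$.

**(O2)** If $u(x)$ is almost surely log-convex, then it is almost surely an exponential. Indeed, for each $s>0$,
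$$u_{t+s}(x)/u_t(x)=\mu_tP_s(x)/\mu_t(x)$$
is both stationary and nondecreasing in $t$, so it is constant.

### 4.1 A criterion for log-convexity

Write $e_q(t)=e^{-qt}\mathbf 1_{t>0}$. For $q_1,\dots,q_n>0$, call $h=e_{q_1}*\dots*e_{q_n}$ a *kernel of weight* $\sum_i(1+q_i^2)^{-1}$.

**Lemma 5.** Let $f:\mathbb R\to(0,\infty)$ be continuous. Suppose that, for every $W$, $f$ is a countable sum of functions $h*g$, where $g\ge0$ and $h$ is a kernel of weight at least $W$. Then $f$ is log-convex.

*Proof.* Let $B>24$ and $\varepsilon=24/B$. Let $h$ be a kernel of weight at least $3(B+1)$. It has at least $75$ factors, so $h\in C^2(\mathbb R)$. Split the factors into three blocks, each of weight at least $B$.

Fix $t>0$ and put $\theta=h'(t)/h(t)$. The function $h'+q_ih$ is the convolution of the other factors, so $q_i+\theta>0$ for all $i$. The probability density $\rho(s)\propto e^{-\theta s}h(s)$ is that of a sum of independent exponential variables with rates $q_i+\theta$. It is log-concave and $\rho'(t)=0$, so its maximum is at $t$.

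Write $\rho=\rho_1*\rho_2*\rho_3$ according to the blocks, with standard deviations $\sigma_1\le\sigma_2\le\sigma_3$. Since $(q_i+\theta)^2\le(1+q_i^2)(1+\theta^2)$,
$$\sigma_1^2\ge B/(1+\theta^2).$$
A log-concave density with standard deviation $\sigma$ has maximum between $1/(\sqrt{12}\,\sigma)$ and $1/\sigma$ (see [5]). Hence $\rho(t)\ge1/(6\sigma_3)$. By unimodality $\|\rho_j'\|_1=2\|\rho_j\|_\infty$, so
$$|\rho''(t)|\le\|\rho_1'\|_1\|\rho_2'\|_1\|\rho_3\|_\infty\le\frac4{\sigma_1\sigma_2\sigma_3}.$$
It follows that
$$\frac{h''(t)}{h(t)}-\theta^2=(\log\rho)''(t)=\frac{\rho''(t)}{\rho(t)}\ge-\varepsilon(1+\theta^2).$$
Since $\theta^2\ge2a\theta-a^2$ for every real $a$, we obtain on all of $\mathbb R$
$$h''-2(1-\varepsilon)a\,h'+\big((1-\varepsilon)a^2+\varepsilon\big)h\ge0 .$$

This inequality is linear and translation invariant, so $f$ satisfies it in the sense of distributions. Fubini's theorem applies because $f$ is locally bounded and all terms of the sum are nonnegative. Letting $B\to\infty$ shows that $e^{-at}f(t)$ is convex for every $a$. This is equivalent to log-convexity. ∎

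### 4.2 Case (a)

For $s<t$, the forward equation reads
$$u_t(x)=e^{-q(x)(t-s)}u_s(x)+\sum_{y\ne x}q(y,x)\int_s^te^{-q(x)(t-r)}u_r(y)\,dr .$$
We have $u_{t-n}(x)\le u_t(x)P_1(x,x)^{-n}$, and $P_1(x,x)>e^{-q(x)}$ by irreducibility. So the first term vanishes as $s=t-n\to-\infty$, and
$$u(x)=\sum_{y\ne x}q(y,x)\,e_{q(x)}*u(y).\tag{7}$$

For a finite backward path put
$$v_t(x_0,\dots,x_n)=\prod_{i<n}q(x_{i+1},x_i)\;\big(e_{q(x_0)}*\dots*e_{q(x_{n-1})}*u(x_n)\big)(t).$$
By (7), summing over $x_n$ gives $v_t(x_0,\dots,x_{n-1})$. So for fixed $t$ and $x_0$, these numbers are the marginals of a measure of mass $u_t(x_0)$ on infinite backward paths.

Stop each path at the first $n$ with $\sum_{i<n}(1+q(x_i)^2)^{-1}\ge W$. By (a), every infinite path is stopped. Therefore $u_t(x_0)$ is the sum of $v_t$ over the stopped paths, and this set of paths does not depend on $t$.

Lemma 5 and (O2) now give $u_t(x)=u_0(x)e^{-\lambda_xt}$ for some $\lambda_x$. The inequality $u_{t+1}(y)\ge u_t(x)P_1(x,y)$ holds for all real $t$, which forces $\lambda_x=\lambda_y$. So $\mu_0$ is a QSD, and (O1) applies.

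### 4.3 Case (b)

Fix $x\in E$ and $s>0$. Let $f_n$ be the probability that the discrete chain with kernel $P_s$, started at $x$, first returns to $x$ at step $n$.

For $ns\le t\le(n+1)s$ we have $P_{(n+1)s}(x,x)\ge e^{-q(x)s}P_t(x,x)$. So (b) gives $\sum_ne^{\lambda_*ns}P_{ns}(x,x)=\infty$. By the renewal equation, $\sum_nf_ne^{\lambda_*ns}\ge1$.

Put $Z_n=u_{-ns}(x)/u_0(x)$. Decomposing according to the last visit to $x$ before time $0$ gives $\sum_nf_nZ_n\le1$. Moreover,
$$\log Z_n=\big(\log\mu_{-ns}(x)-\log\mu_0(x)\big)-\log\mu_{-ns}P_{ns}1 .$$
The bracket is a difference of two variables with the same law. It is bounded above, because $Z_n\le1/P_{ns}(x,x)$. Truncating both variables and applying monotone convergence to the positive and negative parts shows that it has mean zero. By (1), $\mathbb E\log Z_n=\lambda_*ns$. Jensen's inequality now gives
$$1\ge\sum_nf_n\mathbb EZ_n\ge\sum_nf_ne^{\lambda_*ns}\ge1 .$$
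Since $f_1>0$, equality in Jensen's inequality forces $Z_1=e^{\lambda_*s}$ almost surely. This holds for every $x$ and $s$, so $\Pi(\mathcal M)=1$.

For a $\lambda_*$-recurrent chain, the $\lambda_*$-invariant measure is unique up to a constant [16]. So $\mathcal M$ is a single point.

### 4.4 Case (c)

Let $P^{[n]}$ be the semigroup of the chain killed also on leaving $\{1,\dots,n\}$. By reversibility its generator has real eigenvalues $-\lambda_{n,i}$, with $0<\lambda_{n,1}\le\dots\le\lambda_{n,n}$. By Cramer's rule, the Laplace transform of $t\mapsto P_t^{[n]}(n,1)$ is a positive multiple of $\prod_i(z+\lambda_{n,i})^{-1}$. So this function is a multiple of a kernel of weight
$$W_n=\sum_i(1+\lambda_{n,i}^2)^{-1}.$$

Decomposing according to the last entrance into $\{1,\dots,n\}$ gives
$$u_t(1)=\sum_{x\le n}u_{t-s}(x)P^{[n]}_s(x,1)+q(n+1,n)\int_0^sP_r^{[n]}(n,1)\,u_{t-r}(n+1)\,dr .$$
The sum tends to $0$ as $s\to\infty$. Indeed, $u_{t-s}(x)\le u_t(x)/P^{[n+1]}_s(x,x)$, and $\lambda_{n+1,1}<\lambda_{n,1}$ by the Perron–Frobenius theorem.

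Suppose first that $\sup_nW_n=\infty$. Then Lemma 5 and (O2) show that $u(1)$ is an exponential. The forward equation at $x$ determines $u(x+1)$ from $u(x)$ and $u(x-1)$. So every $u(x)$ is a multiple of the same exponential, and (O1) applies.

Suppose instead that $\sup_nW_n<\infty$. Write $P^{[n]}_t(1,1)=\int e^{-\lambda t}\psi_n(d\lambda)$, where $\psi_n$ is a probability measure on the points $\lambda_{n,i}$. Since $P_t^{[n]}(1,1)\uparrow P_t(1,1)$, the $\psi_n$ converge weakly to a measure $\psi$ with $P_t(1,1)=\int e^{-\lambda t}\psi(d\lambda)$.

The number of atoms of $\psi_n$ in any bounded interval is bounded in $n$. So the support of $\psi$ is discrete, and its least point is an atom. That point is $\lambda_*$, because $\mathbb P_1(\tau>t)=\kappa(1)\int_t^\infty P_s(1,1)\,ds$. Hence (b) holds.

Finally, any $\nu\in\mathcal M$ has $\nu(1)=\lambda_*/\kappa(1)$, and the forward equations determine the rest of $\nu$.

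### 4.5 Case (d)

Let individuals reproduce at rate $1$, with mean offspring number $\bar m<1$. The function $p(r)=\mathbb P_1(\tau>r)$ tends to $0$ and satisfies $p'=-(1-\bar m)p+o(p)$. So $\lambda_*=1-\bar m$, and $p(r+s)/p(r)\to e^{-\lambda_*s}$ as $r\to\infty$.

By the branching property,
$$u_s(E)=\sum_xu_{-r}(x)\big(1-(1-p(r+s))^x\big).$$
The ratio $(1-(1-p)^x)/p$ is nonincreasing in $p$. So for $s\ge0$ we have $u_s(E)/p(r+s)\ge u_0(E)/p(r)$. Letting $r\to\infty$ gives $\mu_0P_s1\ge e^{-\lambda_*s}$. By (1), equality holds almost surely, and so
$$\sum_x\mu_0(x)(1-p(s))^x=1-e^{-\lambda_*s}\qquad(s\ge0).$$
This determines the generating function of $\mu_0$. Thus $\Pi$ is an invariant point mass, and (O1) applies. Every element of $\mathcal M$ satisfies the same identity, which gives uniqueness. ∎

## 5. Proof of Theorem 3

The chain contains very accurate circular clocks, which are entered at a uniformly random phase. A single particle entering a clock therefore shows no periodicity. In the particle system, resampling synchronises the particles inside a clock, and their output oscillates. Since $\sum d_n^{-2}<\infty$, the oscillation survives the descent to the origin.

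### 5.1 Construction

**The ray.** The ray is $\{0,1,2,\dots\}$, with jumps $n\to n-1$ at rate $d_n$. The descent time from $n$ to $0$ has moment generating function
$$\Lambda_n(z)=\prod_{j\le n}\frac{d_j}{d_j-z}\qquad(\operatorname{Re}z\le5).$$
Since $\sum d_j^{-2}<\infty$, there is $\eta>0$ such that
$$\frac{|\Lambda_n(\theta-\mathrm i)|}{\Lambda_n(\theta)}=\prod_{j\le n}\big(1+(d_j-\theta)^{-2}\big)^{-1/2}\ge\eta\qquad(n\ge1,\ 1\le\theta\le2).\tag{8}$$
Since $\sum1/d_j=\infty$, we can fix $1\le\ell_0<\ell_1<\cdots$ with
$$\Lambda_{\ell_{k-1}}(2)\le\tfrac\eta2\,\Lambda_{\ell_k}(1).\tag{9}$$

**The clocks.** We will choose integers $2\le N_1<N_2<\cdots$. Put
$$\theta_k=1+1/k,\qquad a_k=N_k^{-3},\qquad R_k=N_k^2 .$$
The clock $C_k$ is a copy of the set of $R_k$-th roots of unity, disjoint from the ray and the other clocks. The remaining transitions are as follows.

* From $0$, the chain is killed at rate $4$, and jumps to a uniform point of $C_k$ at rate $a_k$.
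* From $z\in C_k$, it rotates to $ze^{2\pi \mathrm i/R_k}$ at rate $1/\sin(2\pi/R_k)$.
* From $z\in C_k$, it jumps to $\ell_k$ at rate $\theta_k(1+\operatorname{Re}z)/2$, and to $\ell_{k-1}$ at rate $\theta_k(1-\operatorname{Re}z)/2$.

The function $z$ is an eigenfunction of the rotation, with eigenvalue $\mathrm i-\gamma_k$, where $\gamma_k=\tan(\pi/R_k)$. The total exit rate from $C_k$ is $\theta_k$ at every phase.

Put
$$B_k=\{0,\dots,\ell_k\}\cup C_1\cup\dots\cup C_{k-1},\qquad E_k=B_k\cup C_k,\qquad \alpha_k=a_k\Lambda_{\ell_k}(5).$$

**Choice of $N_k$.** We choose $N_k$ inductively, so large that:

- (C1) $8k^2\alpha_k\le2^{-k}$, and $\alpha_k\le\alpha_{k-1}/2$ for $k\geq2$.
- (C2) $D_k\,\alpha_k\log(1/a_k)\le1/k$ for $k\ge2$.
- (C3) $2N_ja_k\epsilon_k^{-N_j}\le2^{-k}e^{-N_j}$ for all $j<k$.
- (C4) $N_k$ exceeds a threshold found in §5.3, which depends on $N_1,\dots,N_{k-1}$ but not on later choices.

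The constant $D_k$ is defined in §5.2, and $\epsilon_k>0$ is a lower bound for $\min_{x\in E_k}P_1(x,0)$. Neither depends on any $N_j$. For $\epsilon_k$, this is because clocks are left at a rate in $[1,2]$ and (C1) gives $4\le q(0)\le5$. Condition (C1) also gives $\sum_{j\ge k}a_j\le2a_k$.

The chain is irreducible and non-explosive, and $\tau<\infty$ almost surely. Since $\sum 1/d_n=\infty$ and $\ell_k\to\infty$, we have $\mathbb P_x(\tau\le t)\to0$ as $x\to\infty$. Clocks are finite and are entered only from $0$, which proves part 2 of the theorem.

**A truncated chain.** Let $s_j$ be the density of the descent time from a point chosen uniformly in $\{\ell_{j-1},\ell_j\}$. The duration of an excursion from $0$ through $C_j$ has density $f_j=\theta_je_{\theta_j}*s_j$. Write $\hat f(z)=\int_0^\infty e^{zt}f(t)\,dt$.

For $k\ge2$, let $\beta_k=(\theta_{k-1}+\theta_k)/2\in(\theta_k,2)$. For $j<k$ we have $\theta_j-\beta_k\ge1/(4j^2)$. So (C1) gives
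$$\sum_{j<k}a_j\hat f_j(\beta_k)\le\sum_j8j^2\alpha_j\le1 .\tag{10}$$

Let $\sigma$ be the hitting time of $0$. Put $g_k(x)=\mathbb E_xe^{\beta_k\sigma}$ on $B_k$, so that $g_k(0)=1$, and put $g_k=1$ off $B_k$. Then
$$Qg_k\le-\beta_kg_k\quad\text{on }B_k.\tag{11}$$
Indeed, equality holds on $B_k\setminus\{0\}$, and $Qg_k(0)\le-3$ by (10).

Let $P^{(k)}$ be the semigroup on $B_k$ of the chain killed also on entering any $C_j$ with $j\ge k$. Put $p_k(t)=P_t^{(k)}(0,0)$. By (11),
$$P^{(k)}_t(x,0)\le g_k(x)e^{-\beta_kt}.\tag{12}$$
The forward equation is $p_k'=-q(0)p_k+\sum_{j<k}a_j\,p_k*f_j$. It gives $p_k'=O(e^{-\beta_kt})$ and
$$\hat p_k(z)=\Big(q(0)-z-\sum_{j<k}a_j\hat f_j(z)\Big)^{-1}\qquad(\operatorname{Re}z<\beta_k).$$
By (10),
$$\tfrac19\le|\hat p_k(z)|\le1\qquad\text{for }z=\theta_k\text{ and }z=\theta_k-\mathrm i.\tag{13}$$

### 5.2 The Yaglom limit

Let $p(t)=P_t(0,0)$. We first prove that $p'/p\to-1$.

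Fix $k\ge2$. Considering a single long visit to $C_k$ gives $p(t)\ge c_ka_ke^{-\theta_kt}$ for $t\ge1$, where $c_k>0$ does not depend on any $N_j$. Also $p_k(t)\le\min(p(t),e^{-\beta_kt})$. Therefore $p_k$ and $p_k'$ are $o(p)$, and
$$\int_0^\infty \frac{p_k(t)}{p(t)}\,dt\le D_k\log(1/a_k)\tag{14}$$
for a constant $D_k$ that does not depend on any $N_j$.

Decomposing at the first entrance into a clock of index at least $k$ gives
$$p=p_k+\sum_{j\ge k}a_j\,p_k*f_j*p .$$
We have $f_j(0)=0$ and $f_j'+f_j=\theta_js_j-f_j/j$. Hence
$$|p'+p|\le|p_k'+p_k|+\frac pk+2\sum_{j\ge k}a_j\,p_k*s_j*p .$$
Now $p(t)\ge p(r)p(v)p(t-r-v)$ and $p(v)\ge e^{-5v}$. With (14), this gives
$$p_k*s_j*p\le D_k\log(1/a_k)\,\Lambda_{\ell_j}(5)\,p .$$
By (C1) and (C2), $\limsup_{t\to\infty}|p'/p+1|\le5/k$. Since $k$ is arbitrary, $p'/p\to-1$.

It follows that $S(t):=\mathbb P_0(\tau>t)=4\int_t^\infty p\sim4p(t)$. So $\lambda_*=1$ and (F) holds. Moreover, $p(t-v)/p(t)\to e^v$, and this ratio is at most $C_\varepsilon e^{(1+\varepsilon)v}$ for $0\le v\le t$ and any $\varepsilon>0$. The same statements hold for $S$.

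For every $s$ and every finite set $K$,
$$\Phi_t\delta_0(K^c)\,\inf_{x\notin K}\mathbb P_x(\tau>s)\le S(t+s)/S(t)\to e^{-s}.$$
By (F), the family $(\Phi_t\delta_0)$ is therefore tight. We have $\Phi_t\delta_0(0)\to1/4$. For $y\in C_k$, dominated convergence gives
$$\Phi_t\delta_0(y)=\frac{a_k}{R_kS(t)}\int_0^tp(t-v)e^{-\theta_kv}\,dv\longrightarrow\frac{ka_k}{4R_k}.$$

Let $\nu=\lim_n\Phi_{t_n}\delta_0$ be a limit point. Then $e^s\nu P_s=\lim_n\Phi_{t_n+s}\delta_0$. So, when $y$ is $0$ or a clock site, $e^s\nu P_s(y)$ depends neither on $s$ nor on the limit point.

The forward equation at the ray site $n$ expresses $\nu P_s(n+1)$ in terms of $\nu P_s(n)$, its derivative, and finitely many clock values. By induction, the same independence holds at every site. Thus $\Phi_t\delta_0\to\nu$ and $\nu\in\mathcal M$.

Any element of $\mathcal M$ has mass $1/4$ at $0$. Its values on $C_k$ then solve a linear system, which is nonsingular because $\theta_k>1$. Its values on the ray follow by the same recursion. Hence $\mathcal M=\{\nu\}$.

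From any $x$, the time $\sigma$ has an exponential moment of some order greater than $1$. The Markov property at $\sigma$ and dominated convergence give $P_t(x,\cdot)/S(t)\to\mathbb E_x[e^\sigma]\,\nu$ in $\ell^1$. This proves part 1.

### 5.3 Failure of selection

Fix a large $k$. Consider the stationary system with $N=N_k$ particles, which exists by Theorem 1, and let $\mathcal L$ be its generator. We drop the index $k$ from $\theta,\beta,a,\gamma,g$, and write $m=m^N$.

Positive constants $c,C$, and the implied constants below, may depend on $k,N_1,\dots,N_{k-1}$. They do not depend on $N$ or on later choices satisfying (C1)–(C3). The notation $o(1)$ refers to $N\to\infty$, with the same uniformity.

We use the identity $\mathbb E\mathcal LF=0$ only for bounded $F$ such that the transitions changing $F$ have bounded total rate. Let $n$ be the number of particles in $C_k$. For $n\ge1$, let $\Psi\in\mathbb C$ be the average of their phases.

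**Step 1: later clocks are unoccupied.** Let $H$ be the least $j\ge1$ such that all particles lie in $E_j$, and let $j>k$. From $H=j$, all particles are at $0$ one time unit later with probability at least $\epsilon_j^N$. Passing from $H<j$ to $H\ge j$ requires a jump from $0$ into a clock of index at least $j$. By stationarity,
$$\epsilon_j^N\,\mathbb P(H=j)\le\mathbb P(H_0\ge j,H_1<j)=\mathbb P(H_0<j,H_1\ge j)\le2Na_j .$$
By (C3), $\mathbb P(H>k)\le e^{-N}$.

**Step 2: the clock synchronises.** Put $V=1-|\Psi|^2$ if $n\ge1$, and $V=0$ if $n=0$. Four kinds of transition affect $V$.

* *Exit.* At rate $\theta n$, a uniformly chosen clock particle leaves. For $n\ge2$, this changes $\Psi$ by a centred variable with second moment $V/(n-1)^2$. The contribution to $\mathcal LV$ is $-\theta nV/(n-1)^2\le-V/N$. For $n\le1$, both the contribution and $V$ are $0$.
* *Duplication.* A uniformly chosen clock particle is copied. This changes $\Psi$ by a centred variable, so the contribution is at most $0$.
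* *Entry.* Jumps of the underlying chain from $0$ into $C_k$ contribute at most $Na$.
* *Rotation.* For distinct particles, $z_j\bar z_l$ is an eigenfunction with eigenvalue $-2\gamma$. The contribution is at most $2\gamma$.

Therefore $\mathbb EV\le N(Na+2\gamma)=O(1/N)$, and
$$\mathbb P(n\ge1,\ |\Psi|<1/2)=o(1).\tag{15}$$

**Step 3: the clock is empty or macroscopically occupied.** We show that, for some $\varepsilon'>0$ independent of $N$,
$$\mathbb P(1\le n\le\varepsilon'N)=o(1),\qquad\mathbb E[m(0);\,n=0]=o(1).\tag{16}$$

Put $y=n/m(g)$, and note that $1\le g\le C$. The transitions changing $n$ or $m(g)$ have total rate at most $CN$. Each changes $m(g)$ by $O(1/N)$ and $n$ by at most $1$. So
$$\Delta y=\frac{\Delta n}{m(g)}-\frac{n\,\Delta m(g)}{m(g)^2}+O\Big(\frac{|\Delta n|}N+\frac n{N^2}\Big).\tag{17}$$

Let $\mathcal L'$ be $\mathcal L$ without the entries into $C_k$. Each clock particle is duplicated at rate $r=4Nm(0)/(N-1)\le8$. On $\{H\le k\}$, (11) gives
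$$\mathcal L'n=(r-\theta)n,\qquad\mathcal L'm(g)\le(r-\beta)m(g)+Cn/N .$$
Under $\mathcal L'$, the number $n$ changes at rate $O(n)$. Summing (17) over transitions, the terms containing $r$ cancel, and we obtain
$$\mathcal L'y\ge(\beta-\theta)y-Cn^2/N,\qquad\sum\text{rate}\cdot(\Delta y)^2\le Cn,\qquad|\Delta y|\le C .$$

Choose $\varepsilon>0$ and $b\in(0,1]$ small enough, independently of $N$, and put $F=e^{-by}$. Taylor's formula gives $\mathcal L'F\le-cnF$ on $\{H\le k,\ n\le\varepsilon N\}$. An entry occurs at rate $Na\,m(0)$, increases $n$ by one, and leaves $m(g)$ unchanged. So on that set,
$$\mathcal LF\le-c\big(n+N^{-2}m(0)\big)F .$$

Everywhere we have $\mathcal LF\le CNF$ and $e^{-n}\le F\le1$. When $n>\varepsilon N$ we have $F\le e^{-cN}$. Step 1 and $\mathbb E\mathcal LF=0$ now give, for some $c'>0$ independent of $N$,
$$\mathbb E\big[(n+N^{-2}m(0))e^{-n};\ H\le k,\ n\le\varepsilon N\big]\le CNe^{-c'N}.$$
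Together with Step 1, this proves (16) with $\varepsilon'=\min(\varepsilon,c'/2)$.

**Step 4: a synchronised clock forces oscillation at $0$.** Call $\mu\in\mathcal P(E)$ *synchronised* if it is supported on $E_k$, has $\mu(C_k)\ge\varepsilon'$, and has mean phase $\Psi$ on $C_k$ with $|\Psi|\ge1/2$.

Start one copy of $X$ from such a $\mu$. It jumps from $0$ into a clock of index at least $k$ before time $t$ with probability at most $2at$. Apart from this event, the initial mass on $B_k$ contributes $O(e^{-\beta t})$ to $\mu P_t(0)$, by (12).

The initial mass on $C_k$ exits at time $v$, to $\ell_k$ or to $\ell_{k-1}$ respectively, with density
$$\tfrac\theta2\,\mu(C_k)\,e^{-\theta v}\big(1\pm\operatorname{Re}(\Psi e^{(\mathrm i-\gamma)v})\big).$$
We convolve these densities with $s\mapsto P^{(k)}_s(\ell,0)$ for $\ell=\ell_k$ and $\ell=\ell_{k-1}$. That function obeys (12) and has transform $\Lambda_\ell\,\hat p_k$. The result is
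$$e^{\theta t}\mu P_t(0)=\tfrac\theta2\,\mu(C_k)\big(U+\operatorname{Re}(\Psi We^{\mathrm it})\big)+O\big(e^{-(\beta-\theta)t}+\gamma t+ate^{2t}\big),\tag{18}$$
where
$$U=\big(\Lambda_{\ell_k}(\theta)+\Lambda_{\ell_{k-1}}(\theta)\big)\hat p_k(\theta),\qquad W=\big(\Lambda_{\ell_k}(\theta-\mathrm i)-\Lambda_{\ell_{k-1}}(\theta-\mathrm i)\big)\hat p_k(\theta-\mathrm i).$$
By (8), (9) and (13),
$$\tfrac29\le U\le2\Lambda_{\ell_k}(\theta),\qquad|W|\ge\tfrac\eta{18}\Lambda_{\ell_k}(\theta).$$
Hence $|\Psi W|\ge\eta U/72$. This bound on the relative amplitude does not depend on $k$.

Choose $T$ large, independently of $N$, and then $N$ large. By (18), for every synchronised $\mu$, the function
$$s\mapsto e^{\theta s}(\Phi_T\mu)P_s(0),\qquad0\le s\le2\pi,$$
has maximum at least $1+\eta/50$ times its minimum.

On the other hand, if $\|\mu'-\nu\|\le2\delta$, then $e^{\theta s}\mu'P_s(0)$ is within $2\delta e^{4\pi}$ of $e^{s/k}/4$ on $[0,2\pi]$. Choose $\delta\in(0,1/8)$ and $k_0$, depending only on $\eta$, so that for $k\ge k_0$ this makes the ratio of maximum to minimum less than $1+\eta/50$. For $k\ge k_0$ we conclude that
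$$\|\Phi_T\mu-\nu\|>2\delta\quad\text{for every synchronised }\mu.\tag{19}$$

**Step 5: conclusion.** By Step 1 and (15), $m_0$ is synchronised with probability at least $\mathbb P(n>\varepsilon'N)-o(1)$. Given such an $m_0$, choose a function $0\le f\le1$ witnessing (19). Apply (3) to $f$, using $m_0P_T1\ge e^{-4T}$. Since $m_T$ has the law of $m$,
$$\mathbb P(\|m-\nu\|>\delta)\ge\mathbb P(n>\varepsilon'N)-o(1).$$
Since $\nu(0)=1/4$, the second part of (16) gives
$$\mathbb P(\|m-\nu\|>\delta)\ge\mathbb P(n=0)-o(1).$$
Adding these inequalities and using the first part of (16), we obtain
$$\mathbb P(\|m-\nu\|>\delta)\ge\tfrac12-o(1).$$
Take the threshold in (C4) so large that the right side is at least $1/3$. Then $\mathbb P(\|m^{N_k}-\nu\|>\delta)\ge1/3$ for all $k\ge k_0$. This proves part 3. ∎
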